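\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\On}{\mathrm{On}}
\newcommand{\Pl}{\mathrm{Pl}}
\newcommand{\Is}{\mathrm{Ising}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\TAP}{\mathrm{TAP}}
\newcommand{\hs}{\hat{\sigma}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[All temperature TAP formula]{All temperature TAP formula for mean field
spin glasses with arbitrary reference measure}
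\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that at every temperature the logarithm of the partition function of a
mixed $p$-spin model equals the maximum of a Thouless-Anderson-Palmer (TAP)
energy with the classical Onsager term, up to an error $O(N^{47/48})$. The
reference measure of the spins may be any probability measure on the sphere,
and a non-linear spike is allowed. The maximum is subject to a condition of
Plefka type that involves only a linear Gaussian field, and is explicit for
Ising and spherical spins. This answers a question of Belius. The proof uses
neither the Parisi formula nor ultrametricity. The Onsager term is extracted by
a Gaussian change of variables, and the Plefka condition by the logarithmic
Sobolev inequality.
\end{abstract}

\maketitle

\section{Introduction}

Belius \cite{Bel22} bounded the free energy of a mixed $p$-spin model from
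above by the maximum of its Thouless-Anderson-Palmer (TAP) energy, for any
reference measure of the spins. He asked for an upper bound that is tight at
every temperature, together with a matching lower bound, to be obtained by
excluding magnetizations through a condition of Plefka type. Here we prove such
a pair of bounds, for every reference measure on the sphere and with a
polynomial error.

We keep the notation of \cite{Bel22}. On $\RR^N$ write $a\cdot b$ and $|a|$ for
the standard inner product and norm, and $\langle a,b\rangle=a\cdot b/N$ and
$\|a\|=|a|/\sqrt N$ for their normalized versions. The closed unit ball, open
unit ball and unit sphere of $\|\cdot\|$ are $B_N$, $B_N^\circ$ and $S_{N-1}$.
The Hamiltonian $H_N$ is the centered Gaussian process on $B_N$ with
\[
\EE[H_N(\sigma)H_N(\sigma')]=N\xi(\langle\sigma,\sigma'\rangle),\qquad
\xi(x)=\sum_{p\ge0}a_px^p,\quad a_p\ge0 .
\]
The external field or spike is a function $f_N:B_N\to\RR$ that depends only on
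the projection $P^U$ onto a subspace $U$ of dimension $K$. Throughout, the
inverse temperature $\beta$ and the other data satisfy
\begin{equation}\label{eq:ass}
0\le\beta\le L,\qquad \xi(1)+\xi'''(1)\le L,\qquad
|f_N(a)-f_N(b)|\le LN\|P^U(a-b)\|
\end{equation}
for some $L<\infty$. Given a probability measure $E$ on $S_{N-1}$ we put
\[
H_N^f=H_N+f_N,\qquad Z_N=E\big[\exp(\beta H_N^f(\sigma))\big].
\]
For $q\in[0,1]$ let
\[
\xi_q(r)=\xi(q+r)-\xi(q)-r\xi'(q),\qquad \theta_q(r)=r\xi_q'(r)-\xi_q(r),\qquad
\On(q)=\xi_q(1-q).
\]
The last of these is the \emph{Onsager term}. An entropy function $I_\bullet$
determines a TAP energy
\begin{equation}\label{eq:TAP}
H_{\TAP}^\bullet(m)=\beta H_N^f(m)+I_\bullet(m)+N\frac{\beta^2}{2}\On(\|m\|^2).
\end{equation}
Our conditions on $m$ are expressed through the \emph{Plefka functional}
\begin{equation}\label{eq:Pl}
\Pl(q,\psi)=\sup_{0\le r\le1-q}
\big\{\psi(\beta^2\xi_q'(r))-\beta^2\theta_q(r)\big\},
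\end{equation}
defined for functions $\psi$ on $[0,\infty)$ with $\psi(0)=0$. Taking $r=0$
shows that $\Pl\ge0$.

For Ising spins and $m\in[-1,1]^N$ the entropy is
\[
I_{\Is}(m)=-\sum_{i=1}^NJ(m_i),\qquad
J(x)=\frac{1+x}2\log(1+x)+\frac{1-x}2\log(1-x).
\]
With $G$ standard normal and $Y_t=\tanh(t+\sqrt t\,G)$, let
\begin{equation}\label{eq:Psi}
\Psi(x,t)=t(1-x^2)-2\EE\big[J(Y_t)-J(xY_t)\big],
\end{equation}
and let $\Pl_{\Is}(m)=\Pl\big(\|m\|^2,\frac1N\sum_i\Psi(m_i,\cdot)\big)$.

\begin{thm}[Ising TAP Formula]\label{thm:ising}
For every $L$ there are $c_0,C>0$ with the following property. Let $E$ be
uniform on $\{-1,1\}^N$, assume \eqref{eq:ass}, and let
\begin{equation}\label{eq:range}
2N^{-1/12}\le\delta\le c_0,\qquad K\le\delta^{3/2}N .
\end{equation}
Then with probability at least $1-Ce^{-N}$
\[
\Big|\log Z_N-\sup_{m\in[-1,1]^N:\,\Pl_{\Is}(m)\le\delta}H_{\TAP}^{\Is}(m)\Big|
\le C\delta^{1/4}N .
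\]
\end{thm}

For spherical spins, $m\in B_N^\circ$ and $q=\|m\|^2$ put
\[
I_{\sph}(m)=\frac N2\log(1-q),\qquad
\Pl_{\sph}(m)=\sup_{0\le x<1}\big\{\beta^2\xi_q((1-q)x)+x+\log(1-x)\big\}.
\]

\begin{thm}[Spherical TAP Formula]\label{thm:sph}
For every $L$ there are $c_0,C>0$ with the following property. Let $E$ be
uniform on $S_{N-1}$ and assume \eqref{eq:ass} and \eqref{eq:range}. Then with
probability at least $1-Ce^{-N}$
\[
\Big|\log Z_N-\sup_{m\in B_N^\circ:\,\Pl_{\sph}(m)\le\delta}H_{\TAP}^{\sph}(m)\Big|
\le C\delta^{1/4}N .
\]
\end{thm}

Expanding to second order at $r=0$ and $x=0$ shows that $\Pl_{\Is}(m)=0$ and
$\Pl_{\sph}(m)=0$ imply the respective classical conditions of Plefka
\cite{Ple82},
\[
\beta^2\xi''(q)\frac1N\sum_{i=1}^N(1-m_i^2)^2\le1
\qquad\text{and}\qquad \beta^2\xi''(q)(1-q)^2\le1 .
\]
The classical conditions alone would not suffice. For $\xi(x)=x^3$ and $f_N=0$
they always admit $m=0$, whose TAP energy is $N\beta^2/2$, while
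$\log Z_N=O(\beta N)$. In the limit the tolerance $\delta$ can be removed, and
at high temperature the condition disappears.

\begin{cor}\label{cor}
Let $\bullet$ stand for $\Is$ or $\sph$, with the corresponding measure $E$.
\begin{enumerate}
\item[a)] If $\beta,\xi,L$ are fixed and $K=o(N)$, then in probability
\[
\frac1N\Big(\log Z_N-\sup_{m:\,\Pl_\bullet(m)=0}H_{\TAP}^\bullet(m)\Big)\to0 .
\]
\item[b)] If $\beta^2\xi''(1)\le1$ then $\Pl_\bullet\equiv0$. Hence the bounds
of \cite[Theorems 1.1 and 1.2]{Bel22} are tight at high temperature, as was
expected there.
\end{enumerate}
\end{cor}

These statements are consequences of our main result, in which $E$ is
arbitrary. A general measure may look very different on different parts of the
slice around $m$, so the Plefka condition has to be imposed on such a part, and
not on $m$ alone. We describe a part by a probability measure $\nu$ on
$S_{N-1}$. Let $\hs=\sigma-m$ and $\alpha=N^{-1/2}$, let $z$ be a standard
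Gaussian vector in $\RR^N$, and define
\begin{equation}\label{eq:psi}
\psi_{m,\nu}(t)=\frac{2}{\alpha(1+\alpha)N}
\log\EE\Big[\nu\big[e^{\sqrt t\,z\cdot\hs-t|\hs|^2/2}\big]^{1+\alpha}\Big].
\end{equation}
This function measures the response of $\nu$ to a linear random field, and does
not involve $H_N$, $\xi$ or $\beta$. Abbreviate
$\Pl(m,\nu)=\Pl(\|m\|^2,\psi_{m,\nu})$. We call $\nu$ \emph{$\delta$-stable at}
$m\in B_N$ if
\begin{enumerate}
\item[(S1)] $|\langle\hs,m\rangle|\le\delta$ for $\nu$-almost every $\sigma$;
\item[(S2)] $\nu[(v\cdot\hs)^2]\le|v|^2/\delta$ for all $v\in\RR^N$;
\item[(S3)] $\Pl(m,\nu)\le\delta$.
\end{enumerate}
The first two conditions say that $\nu$ lives on the slice around $m$ and has
no macroscopic fluctuation in any direction. The third is the Plefka condition.
With $D$ denoting relative entropy, set
\begin{equation}\label{eq:I}
I^*_{E,\delta}(m)=-\inf\{D(\nu\|E):\nu\text{ is $\delta$-stable at }m\}
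\in[-\infty,0].
\end{equation}
This is a deterministic function. Let $H_{\TAP}^{E,\delta,*}$ be the TAP energy
\eqref{eq:TAP} with this entropy.

\begin{thm}[General TAP Formula]\label{thm:gen}
For every $L$ there are $c_0,C>0$ with the following property. Let $E$ be any
probability measure on $S_{N-1}$, assume \eqref{eq:ass}, and let
$N^{-1/12}\le\delta\le c_0$. Then with probability at least $1-Ce^{-N}$
\[
\Big|\log Z_N-\sup_{m\in B_N}H_{\TAP}^{E,\delta,*}(m)\Big|
\le C\Big(\delta^{1/4}N+\sqrt{KN/\delta}\Big).
\]
\end{thm}

For $\delta=N^{-1/12}$ and $K\le N^{7/8}$ the error is $O(N^{47/48})$,
uniformly in $E$. We have not optimized the exponents. The measure $E$ may be,
for instance, uniform on an error correcting code, or the Gibbs measure of a
lattice Ising model. As in \cite{Bel22}, the evaluation of the supremum is a
separate problem, which we do not address.

The upper bound in Theorem \ref{thm:gen} sharpens
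\cite[Theorem 1.3]{Bel22}. The entropy $I_{E,\delta'}(m)$ used there is the
infimum of $\log E[A]$ over half-spaces
$A=\{\langle\lambda,\hs\rangle\ge-\delta'\}$ with $\|\lambda\|=1$. By (S2) a
stable measure gives each of these mass at least $1-(\delta\delta'^2N)^{-1}$,
so for fixed $\delta,\delta'$ the inequality \eqref{eq:cond} yields
$I^*_{E,\delta}\le(1-O(N^{-1}))I_{E,\delta'}+\log2$. The gain can be of order
$N$ at every $\beta>0$. Indeed, if $E$ is uniform on two antipodal points,
$\xi(x)=x^2$ and $f_N=0$, then $\log Z_N=O(\sqrt N)$, whereas the TAP energy of
\cite{Bel22} at $m=0$ is at least $N\beta^2/2-\log2$.

\subsection{Related work and historical remarks}

The TAP energy goes back to \cite{TAP77}, and its convergence condition was
analyzed in \cite{Ple82}. For Ising and spherical spins the limiting free
energy is given by the Parisi formula \cite{Gue03,Tal06a,Tal06b,Pan14}, whose
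proofs rely on the product structure or the symmetry of $E$.

For these two measures, asymptotic TAP representations at all temperatures are
known. Chen and Panchenko \cite{CP18} obtained one for Ising spins, in which
$\|m\|^2$ is restricted in terms of the Parisi measure. Subag \cite{Sub24}
introduced a generalized TAP correction for spherical models, which reduces to
the Onsager term at the largest multisamplable overlap, and he extended this to
several species in \cite{Sub21}. Chen, Panchenko and Subag \cite{CPS23}
developed the Ising theory. Their ``classical TAP representation'' is the
closest earlier result to Theorem \ref{thm:ising}. It gives the limiting free
energy as the maximal classical TAP energy under an approximate replica
symmetry condition on $m$, and is derived from a Parisi-type formula. Thus the
existence of such a formula in the limit $N\to\infty$, for Ising or spherical
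spins in a linear field, is not new. The condition $\Pl_{\sph}=0$ is
Talagrand's replica symmetry criterion \cite{Tal06b} for the model on a slice.

Closer in spirit to \cite{Bel22}, Belius and Kistler \cite{BK19} proved the
TAP-Plefka principle for the spherical $2$-spin model. Belius, Briend and
Fomichov \cite{BBF26} recently extended it to general spectra and spikes of
bounded rank, by an argument that diagonalizes the interaction. Aronow and
Lopatto \cite{AL26} proved rates of convergence in the Parisi formula for the
Sherrington-Kirkpatrick model without field. Their exponents are much better
than ours, for a different formula and for that particular model.

To our knowledge, the one-sided bound of \cite{Bel22} was the only result of
this type for a general reference measure. The polynomial error for general
mixtures, and the treatment of spikes of rank $o(N)$ at all temperatures,
appear to be new already for Ising and spherical spins.

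Several ideas below are borrowed. We recenter the Hamiltonian as in
\cite{BK19,Bel22}. That a suitably constrained free energy concentrates
simultaneously for all $m$ is an insight of Subag \cite{Sub24}, who constrains
many replicas to be orthogonal where we constrain a measure. Lemma
\ref{lem:tail} follows Talagrand's lower tail argument
\cite[Section 2.2]{Tal03}. Proposition \ref{prop:HJ} adapts the Hamilton-Jacobi
approach of Mourrat \cite{Mou21} and the adaptive interpolation of Barbier and
Macris \cite{BM19} to fractional moments and non-product priors. Fractional
moments with an $N$-dependent exponent are also used in \cite{AL26}. The link
between high temperature and the undetectability of a spike appears in
\cite{Che19}, and the use of linear tilts to reduce covariances in
\cite{Eld20}.

\subsection{Overview of article}

Section \ref{sec:sketch} explains the argument informally. Section
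\ref{sec:rec} estimates the covariance of the recentered Hamiltonian, and
Section \ref{sec:frac} identifies the Plefka functional with a fractional
moment of its partition function. The two halves of Theorem \ref{thm:gen} are
proved in Sections \ref{sec:LB} and \ref{sec:UB}. Sections \ref{sec:ising} and
\ref{sec:sph} specialize to product measures and to the sphere. The standard
inequalities that we use are stated in the appendix.

The letters $c,C$ denote positive constants that depend only on $L$ and may
change from one occurrence to the next. We always take $c_0$ small enough in
terms of $L$, which forces $N$ to be large. We write $\nu_A$ for $\nu$
conditioned on $A$, $\MI$ for mutual information, and $G$ for an independent
standard Gaussian vector of the appropriate dimension. Whenever a magnetization
$m$ is under discussion, $q=\|m\|^2$ and $\hs=\sigma-m$.

\section{Sketch of proof}\label{sec:sketch}

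Take $\beta=1$ and $f_N=0$, and define the recentered Hamiltonian $H_N^m$ by
\begin{equation}\label{eq:rec}
H_N(\sigma)=H_N(m)+\nabla H_N(m)\cdot\hs+H_N^m(\hs).
\end{equation}
On the slice around $m$ the last term has variance $N\On(q)$, so the Onsager
term is its annealed free energy. The annealed value is correct for a reference
measure $\nu$ if the moment of order $1+\alpha$ of $\nu[e^{H_N^m}]$ is not much
larger than the first moment predicts. After an auxiliary linear field is
added, this moment solves a Hamilton-Jacobi equation up to a small error, for
any $\nu$. The Hopf-Lax formula for the solution is \eqref{eq:Pl}.

\subsection{Lower bound}
If $\nu$ is stable, then $\log\nu[e^{H_N^m}]$ is a convex function of the
disorder which is close to its annealed value and has a small gradient, on a
set of probability $e^{-CN}$. Its lower tail is then so thin that we can afford
a union bound over a net of all values of $m$ and $\nabla H_N(m)$.

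\subsection{Upper bound}
We must produce a magnetization and a stable measure. First, a well chosen weak
linear field makes the Gibbs measure subgaussian around its mean $m$, so that
it looks like a single pure state. Second, a change of variables shows that in
every such state the mean of $H_N^m$ is at least $N\On(q)-o(N)$. Integration by
parts would suggest this for a fixed $m$, but here it holds for all $m$ at
once. Third, the free energy restricted to pure states at $m$ concentrates so
well that this information passes to typical disorder, with $m$ now
deterministic.

Finally let $\nu$ be the average over the disorder of the optimal pure state at
$m$. The logarithmic Sobolev inequality shows that a sample from this state
carries no more information on the disorder than its energy requires. So the
disorder looks as if a spike drawn from $\nu$ had been planted in it. Since it
is in fact pure noise, such a spike is undetectable, and this is the Plefka
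condition for $\nu$.

\section{The recentered Hamiltonian and its covariance}\label{sec:rec}

Replacing $(\xi,f_N)$ by $(\beta^2\xi,\beta f_N)$ and enlarging $L$, we take
$\beta=1$ in all proofs. Until the last proof of Section \ref{sec:UB} we also
assume that $f_N=0$ and that $\xi$ is a polynomial. No constant will depend on
its degree. Then for a standard Gaussian vector $g$ of finite dimension
\[
H_N(\sigma)=g\cdot\phi(\sigma),\qquad
\phi(\sigma)=\big(\sqrt{a_p}\,N^{(1-p)/2}\sigma^{\otimes p}\big)_{p},
\]
and
\[
H_N^m(\hs)=g\cdot\phi_m(\sigma),\qquad
\phi_m(\sigma)=\phi(\sigma)-\phi(m)-(\hs\cdot\nabla)\phi(m).
\]
We redefine $\xi$ outside $[-1,1]$ by keeping $\xi''$ constant on each of the
two half-lines. Then $\xi\in C^2(\RR)$, $|\xi''|\le C$, and $\xi_q$ is convex
and non-decreasing on $[0,\infty)$.

Let $\cL_N$ be the event that $|H_N|\le CN$ on $B_N$ and that $H_N$ is
$CN$-Lipschitz for $\|\cdot\|$. By Lemma \ref{lem:lip} we can choose $C$ so
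that $\PP(\cL_N)\ge1-e^{-N}$. On $\cL_N$ we have $\|\nabla H_N(m)\|\le C$ and
$|H_N^m(\hs)|\le CN$ for all $m,\sigma\in B_N$.

\begin{lem}\label{lem:cov}
Let $m\in B_N$ and $\sigma,\tau\in S_{N-1}$. Put $a=\langle\hs,m\rangle$,
$b=\langle\hat\tau,m\rangle$, $R=\langle\hs,\hat\tau\rangle$ and
$\Gamma=\phi_m(\sigma)\cdot\phi_m(\tau)/N$. Then
\begin{gather*}
|\Gamma|\le C(a^2+b^2+R^2),\qquad|\Gamma-\xi_q(R)|\le C(|a|+|b|),\\
\big||\phi_m(\sigma)|^2-N\On(q)\big|\le CN|a| .
\end{gather*}
\end{lem}

\begin{proof}
Let $\rho=a+b+R=\langle\sigma,\tau\rangle-q$. Differentiating
$\phi(x)\cdot\phi(y)=N\xi(\langle x,y\rangle)$ gives
\[
\Gamma=\xi_q(\rho)-\xi_q(a)-\xi_q(b)-(\rho-a)\xi_q'(a)-(\rho-b)\xi_q'(b)
+ab\,\xi''(q).
\]
The first two bounds follow from $|\xi_q(x)|\le Cx^2$ and
$|\xi_q'(x)|\le C|x|$. For the third take $\tau=\sigma$, so that $R=1-q-2a$.
\end{proof}

The role of the pure states at $m$ will be played by the set $\cM_m$ of
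probability measures $\mu$ on $S_{N-1}$ such that
\begin{equation}\label{eq:M}
\mu[(v\cdot\hs)^4]\le\Lambda^2|v|^4\ \text{ for all }v\in\RR^N,
\qquad\text{where }\Lambda=\frac1{2\delta}.
\end{equation}
This set is convex and closed in total variation, and its members satisfy
$\mu[(v\cdot\hs)^2]\le\Lambda|v|^2$.

\begin{lem}\label{lem:pure}
Every $\mu\in\cM_m$ satisfies
\[
|\mu[\phi_m]|^2\le C\Lambda,\qquad
\|\mathrm{Cov}_\mu(\phi_m)\|_{\rm HS}\le C\Lambda,\qquad
\big|\mu[|\phi_m|^2]-N\On(q)\big|\le C\sqrt{\Lambda N}.
\]
\end{lem}

\begin{proof}
Let $\sigma,\tau$ be independent with law $\mu$. By \eqref{eq:M} with $v=m$ and
$v=\hat\tau$, the fourth moments of $a,b,R$ are at most $C\Lambda^2/N^2$. Now
use Lemma \ref{lem:cov}, together with
$|\mu[\phi_m]|^2=N\mu^{\otimes2}[\Gamma]$ and
$\|\mathrm{Cov}_\mu(\phi_m)\|_{\rm HS}^2\le\|\mu[\phi_m\phi_m^T]\|_{\rm HS}^2
=N^2\mu^{\otimes2}[\Gamma^2]$.
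\end{proof}

\section{Fractional moments and the Plefka functional}\label{sec:frac}

For a probability measure $\nu$ on $S_{N-1}$ and a bounded vector valued
function $\chi$ of $\sigma$ let
\[
Q_\nu^\chi(x)=\nu\big[e^{x\cdot\chi-|\chi|^2/2}\big],\qquad
\cF(\nu,\chi)=\frac2{\alpha(1+\alpha)N}\log\EE\big[Q_\nu^\chi(G)^{1+\alpha}\big].
\]
In this notation $\psi_{m,\nu}(t)=\cF(\nu,\sqrt t\,\hs)$.

\begin{lem}\label{lem:F}
Write $Q=Q_\nu^\chi$ and let $\sigma$ have law $\nu$. Then
\begin{enumerate}
\item[a)] $(1+\alpha)N\cF(\nu,\chi)\ge2\EE[Q(G)\log Q(G)]
=\nu[|\chi|^2]-2\MI(\sigma;\chi(\sigma)+G)\ge0$;
\item[b)] if $\EE[\log Q(\chi(\tau)+G)]\le M$ for $\nu$-almost every $\tau$,
then $N\cF(\nu,\chi)\le2M+\alpha\sup|\chi|^2$;
\item[c)] $\cF(\nu_A,\chi)\le\cF(\nu,\chi)+2N^{-1/2}\log(1/\nu(A))$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $Q$ is the density of $Y=\chi(\sigma)+G$ with respect to the
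standard Gaussian measure, so $\EE[Q(G)^{1+\alpha}]=\EE[Q(Y)^\alpha]$. Part a)
follows from Jensen's inequality and the chain rule for relative entropy. For
b) condition on $\sigma$ and apply \eqref{eq:conc} to $\log Q$, whose Lipschitz
constant is at most $\sup|\chi|$. Part c) follows from
$Q_{\nu_A}^\chi\le Q/\nu(A)$.
\end{proof}

The next proposition replaces the recentered Hamiltonian by a linear field.

\begin{prop}\label{prop:HJ}
If $|\langle\hs,m\rangle|\le\omega$ for $\nu$-almost every $\sigma$, then
\[
|\cF(\nu,\phi_m)-\Pl(m,\nu)|\le C(\omega+N^{-1/4}).
\]
Moreover $\psi_{m,\nu}$ is non-decreasing, convex and $4$-Lipschitz for every
$m$ and $\nu$.
\end{prop}

\begin{proof}
For $s,t\ge0$ let $\chi=(\sqrt s\,\phi_m,\sqrt t\,\hs)$ and
$F(s,t)=\cF(\nu,\chi)$. Thus $F(1,0)=\cF(\nu,\phi_m)$ and
$F(0,\cdot)=\psi_{m,\nu}$.

\emph{Step 1: an approximate equation.} Let $n=1+\alpha$ and
$Q=Q_\nu^\chi(G)$. Let $\mu$ be the random probability measure with density
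$e^{G\cdot\chi-|\chi|^2/2}/Q$ with respect to $\nu$. For a bounded function
$\varphi$ of $k$ replicas put
\[
M(\varphi)=\EE\big[Q^n\mu^{\otimes k}[\varphi]\big],\qquad
\mathbf E[\varphi]=M(\varphi)/M(1).
\]
Let $R_{ij},\Gamma_{ij}$ be the quantities of Lemma \ref{lem:cov} for replicas
$i$ and $j$. Realize $G\cdot\chi$ as $B_s\cdot\phi_m+B'_t\cdot\hs$ with
independent Brownian motions $B,B'$. All moments of $Q$ and $1/Q$ are finite,
so It\^o's formula gives
\[
\partial_tM(\varphi)=NM\Big(\varphi\Big\{\sum_{i<j\le k}R_{ij}
+(n-k)\sum_{i\le k}R_{i,k+1}+\binom{n-k}2R_{k+1,k+2}\Big\}\Big).
\]
The same formula holds for $\partial_s$ with $\Gamma$ in place of $R$, and all
derivatives are continuous up to $s=0$ and $t=0$. Since
$F=\log M(1)/(N\binom n2)$, the case $k=0$ gives
\[
\partial_sF=\mathbf E[\Gamma_{12}],\qquad
\partial_tF=\mathbf E[R_{12}]=\mathbf E[\|\bar\sigma\|^2],
\qquad\text{where }\bar\sigma=\mu[\hs].
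\]
In particular $0\le\partial_tF\le\min(4,1-q+2\omega)$.

Let $x_1=\mathbf E[R_{12}^2]$, $x_2=\mathbf E[R_{12}R_{13}]$,
$x_3=\mathbf E[R_{12}R_{34}]$ and $x_4=\mathbf E[R_{12}]^2$. The case $k=2$
gives
\begin{align*}
N^{-1}\partial_t^2F&=x_1+2(n-2)x_2+\tbinom{n-2}2x_3-\tbinom n2x_4\\
&=(x_1-2x_2+x_3)+2\alpha(x_2-x_3)+\tfrac12\alpha(1+\alpha)(x_3-x_4).
\end{align*}
The three differences on the last line are non-negative. They equal
$\mathbf E[\langle\hs^1-\bar\sigma,\hs^2-\bar\sigma\rangle^2]$,
$\mathbf E[\langle\hs^1-\bar\sigma,\bar\sigma\rangle^2]$ and the variance of
$\|\bar\sigma\|^2$ under $\mathbf E$. Their sum with weights $1,2,1$ is
$x_1-x_4$, the variance of $R_{12}$. Hence
$\partial_t^2F\ge\frac12\alpha N(x_1-x_4)\ge0$, and the claims on
$\psi_{m,\nu}$ are proved. By Lemma \ref{lem:cov} and a Taylor expansion of
$\xi_q$ at $\mathbf E[R_{12}]$,
\begin{equation}\label{eq:HJ}
|\partial_sF-\xi_q(\partial_tF)|\le\mathrm{err}(s,t):=
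C\omega+CN^{-1/2}\partial_t^2F(s,t).
\end{equation}

Let $\tau=N^{-1/4}$. If $x\mapsto t(x)\ge0$ has derivative at least $1$, then
$\int_0^\tau\partial_t^2F(s,t(x))\,dx\le4$, because $0\le\partial_tF\le4$ and
$\partial_t^2F\ge0$. For such a map we thus have
\begin{equation}\label{eq:avg}
\frac1\tau\int_0^\tau\mathrm{err}(s,t(x))\,dx\le C(\omega+N^{-1/4}).
\end{equation}

\emph{Step 2: lower bound.} Fix $r\in[0,1-q]$ and $x\in[0,\tau]$, and let
$t_s=x+(1-s)\xi_q'(r)$. By \eqref{eq:HJ} and the convexity of $\xi_q$ on
$[0,\infty)$,
\[
\frac d{ds}F(s,t_s)\ge\xi_q(\partial_tF)-\xi_q'(r)\partial_tF-\mathrm{err}(s,t_s)
\ge-\theta_q(r)-\mathrm{err}(s,t_s).
\]
Integrate over $s\in[0,1]$ and average over $x$ using \eqref{eq:avg}. As $F$ is
$4$-Lipschitz in $t$, we get
$F(1,0)\ge\psi_{m,\nu}(\xi_q'(r))-\theta_q(r)-C(\omega+N^{-1/4})$.

\emph{Step 3: upper bound.} For $x\in[0,\tau]$ let $(t_u)_{u\in[0,1]}$ solve
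\[
\dot t_u=\xi_q'(r_u),\qquad r_u=\partial_tF(1-u,t_u),\qquad t_0=x .
\]
The vector field is bounded and non-negative, and it is $C^1$ and
non-decreasing in $t$. So the solution exists and
$\partial t_u/\partial x\ge1$. By \eqref{eq:HJ} we have
$\frac d{du}F(1-u,t_u)\ge\theta_q(r_u)-\mathrm{err}(1-u,t_u)$. Since
$t_1=x+\int_0^1\xi_q'(r_u)\,du$ and $\psi_{m,\nu}$ is convex and $4$-Lipschitz,
\[
F(1,0)\le F(1,x)\le4x+\int_0^1\big\{\psi_{m,\nu}(\xi_q'(r_u))-\theta_q(r_u)
+\mathrm{err}(1-u,t_u)\big\}\,du .
\]
As $0\le r_u\le1-q+2\omega$, the first two terms of the integrand add up to at
most $\Pl(m,\nu)+C\omega$. Averaging over $x$ with \eqref{eq:avg} completes the
proof.
\end{proof}

\section{Proof of general TAP lower bound}\label{sec:LB}

In this section and the next, $N^{-1/12}\le\delta\le c_0$. To leave room for
the approximation of $\xi$ by polynomials, let $I^\gamma(m)$ be defined as in
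\eqref{eq:I}, but with (S3) replaced by $\Pl(m,\nu)\le\gamma$. Put
\[
V_\gamma=\sup_{m\in B_N}\Big\{H_N(m)+I^\gamma(m)+\frac N2\On(\|m\|^2)\Big\}.
\]

\begin{prop}\label{prop:LB}
With probability at least $1-2e^{-N}$ we have
$\log Z_N\ge V_{2\delta}-C\delta^{1/4}N$.
\end{prop}

Let $\eta=\delta^{1/3}$. We begin with a single slice.

\begin{lem}[Onsager correction from below]\label{lem:tail}
Let $\pi$ be a deterministic measure that satisfies {\rm(S1)} at $m$, with
$\Pl(m,\pi)\le3\delta$, and let $u\ge N$. Outside an event of probability
$e^{-u}$, it holds on $\cL_N$ that
\[
\log\pi\big[e^{H_N^m(\hs)}\big]\ge\frac N2\On(q)-C\eta\sqrt{Nu}.
\]
\end{lem}

\begin{proof}
Let $Q_s=Q_\pi^{\sqrt s\phi_m}$ and $k(s)=\EE[Q_s(g)\log Q_s(g)]\ge0$. By
It\^o's formula
\[
k'(s)=\frac1{2s}\EE\big[Q_s(g)|\nabla\log Q_s(g)|^2\big].
\]
Lemma \ref{lem:F} a) and Proposition \ref{prop:HJ} give $k(1)\le C\delta N$. So
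there is an $s\in[1-\eta,1]$ with $k'(s)\le C\eta^2N$. Consider
\[
\mathcal B=\big\{x:Q_s(x)\ge1/4,\ |\nabla\log Q_s(x)|^2\le C\eta^2N\big\}.
\]
For $C$ large enough, $\EE[Q_s(g)]=1$ and Markov's inequality give
$\EE[Q_s(g)1_{\mathcal B}(g)]\ge1/2$. As $\EE[Q_s(g)^2]\le e^{CN}$, the
Cauchy-Schwarz inequality yields $\PP(g\in\mathcal B)\ge e^{-CN}$. By
\eqref{eq:iso}, outside an event of probability $e^{-u}$ there is an
$x\in\mathcal B$ with $|g-x|\le C\sqrt u$. The convex function $\log Q_s$ lies
above its tangent plane at $x$, so
$\log Q_s(g)\ge-\log4-C\eta\sqrt{Nu}$.

On $\cL_N$ we have $(1-\sqrt s)|H_N^m|\le C\eta N$. By Lemma \ref{lem:cov} and
(S1) we have $s|\phi_m|^2\ge N\On(q)-C\eta N$ almost everywhere for $\pi$.
Hence $\log\pi[e^{H_N^m}]\ge\log Q_s(g)+\frac N2\On(q)-C\eta N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:LB}]
The quantity $V_{2\delta}$ is the supremum of
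$H_N(m)-D(\nu\|E)+\frac N2\On(q)$ over pairs $(m,\nu)$ that satisfy (S1), (S2)
and $\Pl(m,\nu)\le2\delta$. On $\cL_N$, a pair with $D(\nu\|E)>CN$ for a large
$C$ has value below $\log Z_N$, so we discard those pairs. Split $B_N$ into at
most $(C/\eta)^N$ cells of $\|\cdot\|$-diameter at most $\eta$. In each cell
that contains the point $m$ of a remaining pair, select one such pair for which
$D(\nu\|E)$ is within $1$ of its infimum over the cell. This selection is
deterministic. On $\cL_N$, restricting the supremum to the selected pairs
changes it by at most $C\eta N$.

Fix an $\eta$-net of the ball $\{\|h\|\le C\}$ in which $\nabla H_N$ takes its
values on $\cL_N$. For a selected pair $(m,\nu)$ and $h$ in this net let
\[
X=\log_+\frac{d\nu}{dE}-h\cdot\hs .
\]
Then $X\ge-CN$. By $x\log x\ge-1$ and (S2),
\[
\nu[X]\le D(\nu\|E)+1+C\sqrt{N/\delta}\le D(\nu\|E)+C\eta N\le CN .
\]
Markov's inequality for $X+CN$ shows that $A=\{X\le\nu[X]+1\}$ has
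$\nu(A)\ge c/N$. Therefore
\[
\log E\big[e^{H_N^m+h\cdot\hs}\big]\ge\log\nu\big[e^{H_N^m-X}\big]
\ge\log\nu_A\big[e^{H_N^m}\big]-D(\nu\|E)-C\eta N .
\]
Also $\Pl(m,\nu_A)\le3\delta$ by Lemma \ref{lem:F} c).

There are at most $(C/\eta)^{2N}$ triples $(m,\nu,h)$. Apply Lemma
\ref{lem:tail} to each $\nu_A$, with $u=CN\log(1/\eta)$. Since
$\eta\sqrt{\log(1/\eta)}\le C\delta^{1/4}$, with probability at least
$1-2e^{-N}$ the event $\cL_N$ occurs and all triples satisfy
\[
\log E\big[e^{H_N^m+h\cdot\hs}\big]\ge-D(\nu\|E)+\frac N2\On(q)-C\delta^{1/4}N.
\]
For each selected pair choose $h$ with $\|h-\nabla H_N(m)\|\le\eta$. By
\eqref{eq:rec} the left-hand side is then at most $\log Z_N-H_N(m)+2\eta N$.
\end{proof}

\section{Proof of general TAP upper bound}\label{sec:UB}

\begin{prop}\label{prop:UB}
With probability at least $1-2e^{-N}$ we have
$\log Z_N\le V_{\delta/2}+C\delta^{1/4}N$.
\end{prop}

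For $m\in B_N$ and $h\in\RR^N$ define
\[
W_{m,h}(x)=\log E\big[e^{x\cdot\phi_m+h\cdot\hs}\big],\qquad
d\cG_{m,h,x}=e^{x\cdot\phi_m+h\cdot\hs-W_{m,h}(x)}\,dE .
\]
Let $\cN$ be the set of pairs $(m,h)$ with $m$ in an $N^{-1}$-net of $B_N$ and
$h$ in an $N^{-1}$-net of a sufficiently large ball $\{\|h\|\le C\}$, both for
$\|\cdot\|$. We can take $|\cN|\le(CN^2)^N$. The first lemma locates a pure
state.

\begin{lem}\label{lem:loc}
On $\cL_N$ there is a pair $(m,h)\in\cN$ such that $\cG_{m,h,g}\in\cM_m$ and
\[
\log Z_N\le H_N(m)+W_{m,h}(g)+C\delta N .
\]
\end{lem}

\begin{proof}
Let $\varepsilon=50\delta\le1$ and let $y\in\RR^N$ be a global maximizer of
\[
\log E\big[e^{H_N(\sigma)+y\cdot\sigma}\big]-\frac{|y|^2}{2\varepsilon}.
\]
Let $\mu$ be the probability measure proportional to
$e^{H_N(\sigma)+y\cdot\sigma}dE$, and let $m_*$ be its mean. The first order
condition is $y=\varepsilon m_*$. Comparing the values at $y+v$ and $y$ gives
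\[
\mu\big[e^{v\cdot(\sigma-m_*)}\big]\le e^{|v|^2/(2\varepsilon)}
\quad\text{for all }v\in\RR^N .
\]
Integrating the resulting tail bound yields
$\mu[(v\cdot(\sigma-m_*))^4]\le16|v|^4/\varepsilon^2$.

Pick $(m,h)\in\cN$ with $\|m-m_*\|\le N^{-1}$ and
$\|h-\nabla H_N(m)-y\|\le N^{-1}$. By \eqref{eq:rec} the exponents that define
$\mu$ and $\cG_{m,h,g}$ differ by a constant plus a function bounded by $1$.
Hence $\cG_{m,h,g}\le e^2\mu$, and
\[
\cG_{m,h,g}[(v\cdot\hs)^4]^{1/4}\le e^{1/2}(2\varepsilon^{-1/2}+1)|v|
\le5\varepsilon^{-1/2}|v|=\Lambda^{1/2}|v| .
\]
The bound on $\log Z_N$ follows from \eqref{eq:rec} and
$\|h-\nabla H_N(m)\|\le\varepsilon+N^{-1}$.
\end{proof}

Next comes a one-sided integration by parts that holds with overwhelming
probability. It rests on the classical change of variables formula for Gaussian
measure.

\begin{lem}\label{lem:jac}
Let $W$ be smooth and convex, and let $s,u>0$. With probability at least
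$1-e^{-u}$,
\[
g\cdot\nabla W(g)\ge\Delta W(g)
-\frac s2\big(\|\nabla^2W(g)\|_{\rm HS}^2+|\nabla W(g)|^2\big)-\frac us .
\]
\end{lem}

\begin{proof}
By convexity the map $x\mapsto x+s\nabla W(x)$ is injective. Its image has
Gaussian measure at most one, that is
\[
\EE\Big[e^{-sg\cdot\nabla W(g)-s^2|\nabla W(g)|^2/2}
\det\big(\mathrm{Id}+s\nabla^2W(g)\big)\Big]\le1 .
\]
Apply Markov's inequality, and use $\log(1+\lambda)\ge\lambda-\lambda^2/2$ for
the eigenvalues $\lambda\ge0$ of $s\nabla^2W(g)$.
\end{proof}

Now fix a deterministic $(m,h)\in\cN$ such that $D(\cdot\|E)$ is finite
somewhere on $\cM_m$. The free energy restricted to pure states is
\begin{align*}
T(x)=T_{m,h}(x)&=\sup_{\mu\in\cM_m}
\big\{x\cdot\mu[\phi_m]+h\cdot\mu[\hs]-D(\mu\|E)\big\}\\
&=W_{m,h}(x)-\inf_{\mu\in\cM_m}D(\mu\|\cG_{m,h,x}).
\end{align*}
By Lemma \ref{lem:pure} the function $T$ is $C\sqrt\Lambda$-Lipschitz. By
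\eqref{eq:csi} the supremum has a unique maximizer $\mu_x$, and
\begin{equation}\label{eq:breg}
0\le D(\mu_x\|\mu_{x'})\le T(x')-T(x)-(x'-x)\cdot\mu_x[\phi_m].
\end{equation}
In particular $x\mapsto\mu_x$ is continuous in total variation, by Pinsker's
inequality. Set
\[
\kappa=\delta^{5/2},\qquad b=1+\kappa .
\]
Given $g$, let $\sigma$ have law $\mu_{bg}$. Let $\nu=\EE[\mu_{bg}]\in\cM_m$ be
the unconditional law of $\sigma$, and let
$\mathcal E=\EE[g\cdot\phi_m(\sigma)]$ be its mean energy. The chain rule gives
$\EE[D(\mu_{bg}\|E)]=\MI(\sigma;g)+D(\nu\|E)$, so
\begin{equation}\label{eq:ET}
\EE[T(bg)]=b\,\mathcal E+h\cdot\nu[\hs]-\MI(\sigma;g)-D(\nu\|E).
\end{equation}
All terms here are finite, since $T$ is Lipschitz and $\phi_m$ is bounded.

\begin{lem}[Information is bounded by energy]\label{lem:info}
We have $\MI(\sigma;g)\le b\,\mathcal E/2$.
\end{lem}

\begin{proof}
For $\rho\in(0,1)$ let $g'=\rho g+\sqrt{1-\rho^2}\,G$. Taking expectations in
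\eqref{eq:breg} with $x=bg$ and $x'=bg'$ gives
$\EE[D(\mu_{bg}\|\mu_{bg'})]\le b(1-\rho)\mathcal E$. The left-hand side can
only decrease when the $g'$-measurable measure $\mu_{bg'}$ is replaced by the
conditional law of $\sigma$ given $g'$. It is therefore at least
\[
\MI(\sigma;g\,|\,g')=\MI(\sigma;g)-\MI(\sigma;g').
\]
Applying \eqref{eq:OU} conditionally on $\sigma$ gives
$\MI(\sigma;g')\le\rho^2\MI(\sigma;g)$. Thus
$(1+\rho)\MI(\sigma;g)\le b\,\mathcal E$, and we let $\rho\uparrow1$.
\end{proof}

\begin{lem}[Construction of a stable measure]\label{lem:stable}
Suppose that
\begin{equation}\label{eq:hyp}
\EE[T(g)]\ge-CN,\qquad\EE[T(bg)]-\EE[T(g)]\ge\kappa N(\On(q)-C\kappa).
\end{equation}
Then, with a larger constant,
$\EE[T(g)]\le I^{\delta/2}(m)+\frac N2\On(q)+C\delta^{1/4}N$.
\end{lem}

\begin{proof}
\emph{Step 1: entropy of $\nu$.} Since $\nu\in\cM_m$ and
$\sqrt{\Lambda N}\le\kappa N$, Lemma \ref{lem:pure} and \eqref{eq:M} give
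\[
\nu[|\phi_m|^2]\le N(\On(q)+C\kappa),\qquad|h\cdot\nu[\hs]|\le C\kappa N .
\]
By \eqref{eq:gibbs}, applied to the law of $g$ given $\sigma$, we have
$b\,\mathcal E-\MI(\sigma;g)\le\frac{b^2}2\nu[|\phi_m|^2]$. With \eqref{eq:ET}
and \eqref{eq:hyp} this yields
\begin{equation}\label{eq:ent}
\EE[T(g)]\le-D(\nu\|E)+\frac N2\On(q)+C\kappa N,
\qquad\text{and so}\qquad D(\nu\|E)\le CN .
\end{equation}

\emph{Step 2: the disorder looks planted.} By \eqref{eq:breg} with $x=bg$ and
$x'=g$ we have $\kappa\mathcal E\ge\EE[T(bg)]-\EE[T(g)]$, so
$\mathcal E\ge N(\On(q)-C\kappa)$. Let $d(\tau)$ be the relative entropy of the
law of $g$ given $\sigma=\tau$ with respect to the law of $\phi_m(\tau)+G$. By
Lemma \ref{lem:info},
\begin{equation}\label{eq:d}
\nu[d]=\MI(\sigma;g)-\mathcal E+\frac12\nu[|\phi_m|^2]
\le\frac12\nu[|\phi_m|^2]-\frac{1-\kappa}2\mathcal E\le C\kappa N .
\end{equation}

\emph{Step 3: the spike is undetectable.} The function
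$\ell=\log_+Q_\nu^{\phi_m}$ is $C\sqrt N$-Lipschitz, and
$\EE[\ell(g)]\le\EE[Q_\nu^{\phi_m}(g)]=1$. Put
$w(\tau)=\EE[\ell(\phi_m(\tau)+G)]\ge0$. By \eqref{eq:gibbs} and
\eqref{eq:conc},
\[
\sqrt\kappa\,\big(w(\sigma)-\EE[\ell(g)\,|\,\sigma]\big)\le d(\sigma)+C\kappa N.
\]
Averaging and using \eqref{eq:d} gives $\nu[w]\le C\delta^{5/4}N$.

\emph{Step 4: conditioning.} For a small constant $c_1$ let
\[
A=\{\sigma:w(\sigma)\le c_1\delta N,\ |\langle\hs,m\rangle|\le c_1\delta\}.
\]
By Markov's inequality
$\nu(A^c)\le C\delta^{1/4}/c_1+\Lambda/(c_1^2\delta^2N)\le Cc_1^{-2}\delta^{1/4}$.
This is at most $1/2$ if $c_0$ is small in terms of $c_1$. Then
$\nu_A\le2\nu$, so $\nu_A$ satisfies (S1) and (S2), and
$\log Q_{\nu_A}^{\phi_m}\le\ell+\log2$. Lemma \ref{lem:F} b) gives
$\cF(\nu_A,\phi_m)\le2c_1\delta+CN^{-1/2}$. By Proposition \ref{prop:HJ},
\[
\Pl(m,\nu_A)\le C(c_1\delta+N^{-1/4})\le C(c_1\delta+\delta^3),
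\]
where $C$ does not depend on $c_1$. Choosing first $c_1$ and then $c_0$ makes
this at most $\delta/2$. Thus $I^{\delta/2}(m)\ge-D(\nu_A\|E)$. Finally
\eqref{eq:cond} and $D(\nu\|E)\le CN$ give
$D(\nu_A\|E)\le D(\nu\|E)+C\delta^{1/4}N$, and we conclude by \eqref{eq:ent}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:UB}]
Let $u=3N\log N$. Since $u/N^2\le CN^{-11/12}\le C\delta^{11}$,
\begin{equation}\label{eq:par}
\Lambda\sqrt u\le C\kappa N,\qquad\sqrt{\Lambda u}\le C\kappa^2N .
\end{equation}
For each $(m,h)\in\cN$ we require the conclusion of Lemma \ref{lem:jac} for
$W=W_{m,h}$ and $s=\sqrt u/\Lambda$. If $T_{m,h}$ is finite we also require
\begin{equation}\label{eq:Tconc}
\big|T_{m,h}(b'g)-\EE[T_{m,h}(b'g)]\big|\le C\sqrt{\Lambda u}
\quad\text{for }b'\in\{1,b\}.
\end{equation}
By \eqref{eq:conc}, all these requirements hold outside an event of probability
$5|\cN|e^{-u}\le e^{-N}$. Assume that they do and that $\cL_N$ occurs.

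Take $(m,h)$ from Lemma \ref{lem:loc}, and drop these subscripts. As
$\cG_{m,h,g}\in\cM_m$, the function $T$ is finite and $T(g)=W(g)\ge-CN$. The
gradient and Hessian of $W$ at $g$ are the mean and covariance of $\phi_m$
under $\cG_{m,h,g}$. Lemmas \ref{lem:pure} and \ref{lem:jac} and
\eqref{eq:par} therefore give
\[
g\cdot\nabla W(g)\ge N\On(q)-C\Lambda\sqrt u\ge N(\On(q)-C\kappa).
\]
Using $\cG_{m,h,g}$ as a competitor in the supremum that defines $T(bg)$, we
get
\[
T(bg)\ge T(g)+\kappa\,g\cdot\nabla W(g)\ge T(g)+\kappa N(\On(q)-C\kappa).
\]
By \eqref{eq:par} and \eqref{eq:Tconc}, the deterministic numbers
$\EE[T(g)]$ and $\EE[T(bg)]$ attached to this element of $\cN$ satisfy
\eqref{eq:hyp}. Lemma \ref{lem:loc}, \eqref{eq:Tconc} and Lemma
\ref{lem:stable} now yield
\begin{align*}
\log Z_N&\le H_N(m)+\EE[T(g)]+C\delta N\\
&\le H_N(m)+I^{\delta/2}(m)+\frac N2\On(q)+C\delta^{1/4}N .\qedhere
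\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
First let $f_N=0$ and let $\xi$ be general. Fix $N$ and $\delta$, and truncate
$\xi$ and $H_N$ at degree $P$. As $P\to\infty$ the truncations of $\xi$
converge in $C^1([0,1])$, and those of $H_N$ converge uniformly in probability
by Lemma \ref{lem:lip}. Since $\psi_{m,\nu}$ is $4$-Lipschitz, for large $P$
the truncation changes $\Pl(m,\nu)$ by at most $\delta/2$, uniformly in
$(m,\nu)$. So for large $P$, with probability at least $1-e^{-N}$,
\[
|\log Z_N-\log Z_N^{(P)}|\le1,\qquad
V^{(P)}_{\delta/2}-1\le V_\delta\le V^{(P)}_{2\delta}+1 .
\]
Propositions \ref{prop:LB} and \ref{prop:UB} give the theorem in this case.

For general $f_N$ apply this case to the measure $E^f=e^{f_N}E/E[e^{f_N}]$. We
have
\[
\log E[e^{f_N}]-D(\nu\|E^f)=\nu[f_N]-D(\nu\|E).
\]
By \eqref{eq:ass} and (S2), every measure that is $\delta$-stable at $m$
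satisfies
\[
|\nu[f_N]-f_N(m)|\le CN\nu[\|P^U\hs\|]\le C\sqrt{KN/\delta}.\qedhere
\]
\end{proof}

\section{Product measures and proof of Ising TAP formula}\label{sec:ising}

For a probability measure $\nu$ on $S_{N-1}$ with mean $\bar m$ and
$\bar q=\|\bar m\|^2$, and for $\sigma$ of law $\nu$, put
\begin{gather*}
\bar\psi_\nu(t)=t(1-\bar q)-\frac2N\MI(\sigma;\sqrt t\,\sigma+z),\qquad
\overline{\Pl}(\nu)=\Pl(\bar q,\bar\psi_\nu),\\
\Phi(\nu)=H_N^f(\bar m)-D(\nu\|E)+\frac N2\On(\bar q).
\end{gather*}
The following form of the upper bound serves both this section and the next.

\begin{lem}\label{lem:mean}
Assume \eqref{eq:ass} and \eqref{eq:range}, and let $E$ be arbitrary. With
probability at least $1-Ce^{-N}$ there is a $\nu$ with
\[
\overline{\Pl}(\nu)\le\delta,\qquad D(\nu\|E)\le CN,\qquad
\log Z_N\le\Phi(\nu)+C\delta^{1/4}N .
\]
\end{lem}

\begin{proof}
Work on $\cL_N$ and apply Theorem \ref{thm:gen} with $\delta/2$. Take a pair
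$(m,\nu)$ that attains the supremum to within $1$. By (S2) we have
$\|m-\bar m\|^2\le2/(\delta N)\le N^{-2/3}$, which gives the third claim. The
second follows from it, since $\log Z_N\ge f_N(0)-CN$ and
$H_N^f\le f_N(0)+CN$.

As $\nu[\|\hs\|^2]\ge1-\bar q$, Lemma \ref{lem:F} a) gives
$\bar\psi_\nu(t)\le\psi_{m,\nu}(t)+4\alpha t$. Writing $r=(1-q)x$ in
\eqref{eq:Pl} shows that $\Pl(q,\psi)$ is $C$-Lipschitz in $q$ when $\psi$ is
$4$-Lipschitz. Hence $\overline{\Pl}(\nu)\le\delta/2+CN^{-1/3}\le\delta$.
\end{proof}

For product reference measures only product measures $\nu$ matter. We prove
this for blocks of coordinates, which also covers vector spins.

\begin{prop}\label{prop:prod}
Split the coordinates into blocks of sizes $d_j\le L$, and let $E$ be a product
of probability measures on the spheres $\{x\in\RR^{d_j}:|x|^2=d_j\}$. Assume
\eqref{eq:ass} and \eqref{eq:range}. With probability at least $1-Ce^{-N}$,
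\[
\big|\log Z_N-\sup_\pi\Phi(\pi)\big|\le C\delta^{1/4}N,
\]
where $\pi\ll E$ runs over the products over blocks with
$\overline{\Pl}(\pi)\le\delta$.
\end{prop}

\begin{proof}
Let $\nu$ be as in Lemma \ref{lem:mean}, and let $\pi$ be the product of its
block marginals. It has the same mean, and $D(\pi\|E)\le D(\nu\|E)$. The
channel $\sigma\mapsto\sqrt t\,\sigma+z$ acts independently on the blocks. So
its mutual information is at most the sum of those of the blocks, with equality
for independent inputs. Thus $\bar\psi_\pi\le\bar\psi_\nu$, which proves the
upper bound on $\log Z_N$.

Conversely, let $\pi$ be as in the statement, with mean $m$. On $\cL_N$ we may
assume $D(\pi\|E)\le CN$, as otherwise $\Phi(\pi)\le\log Z_N$. For
$t\le\xi'(1)$ the variable $Q_\pi^{\sqrt t\hs}(z)$ is a product of independent
factors $Q_j$ of mean one. They satisfy $|\log Q_j|\le C(1+|z_j|)$, where $z_j$
is the $j$-th block of $z$. Hence
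\[
\log\EE[Q_j^{1+\alpha}]\le\EE[Q_j(Q_j^\alpha-1)]
\le\alpha\EE[Q_j\log Q_j]+C\alpha^2 .
\]
Summing over $j$ and using the identity in Lemma \ref{lem:F} a) gives
$\psi_{m,\pi}(t)\le\bar\psi_\pi(t)+C\alpha$.

The covariance matrix of $\pi$ is at most $L\,\mathrm{Id}$, so
$A=\{|\langle\hs,m\rangle|\le\delta\}$ has $\pi(A^c)\le C/(\delta^2N)$. By
Lemma \ref{lem:F} c) the measure $\pi_A$ is $2\delta$-stable at $m$, and by
\eqref{eq:cond} we have $D(\pi_A\|E)\le D(\pi\|E)+C\delta^{-2}$. Theorem
\ref{thm:gen} with $2\delta$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ising}]
A product measure $\pi$ on $\{-1,1\}^N$ is determined by its mean $m$, and
$D(\pi\|E)=-I_{\Is}(m)$. Let $\sigma_1=\pm1$ have mean $x$ and let
$y=t\sigma_1+\sqrt t\,G$. Then $|y|$ is independent of $\sigma_1$. Given $|y|$,
the sign of $y$ is $\sigma_1$ times an independent sign of mean $\tanh|y|$. A
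sign of mean $a$ has entropy $\log2-J(a)$, so
$\MI(\sigma_1;y)=\EE[J(Y_t)-J(xY_t)]$. Therefore
$\bar\psi_\pi=\frac1N\sum_i\Psi(m_i,\cdot)$, and Proposition \ref{prop:prod}
is the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} for Ising spins]
Since $J(x)=\sum_{k\ge1}x^{2k}/(2k(2k-1))$, the function $\Psi(x,t)$ is convex
in $x^2$.

a) Use Theorem \ref{thm:ising} with
$\delta_N=\max(2N^{-1/12},(K/N)^{2/3})\to0$. On $\cL_N$ the functions
$H_{\TAP}^{\Is}/N$ have a common modulus of continuity for $\|\cdot\|$. So it
suffices to show that any sequence $m=m^{(N)}$ with $\Pl_{\Is}(m)\to0$ is,
along a subsequence, at distance $o(1)$ from $\{\Pl_{\Is}=0\}$.

Order the coordinates so that $m_i^2$ is non-decreasing, and let $w_N$ equal
$m_i^2$ on $(\frac{i-1}N,\frac iN]$. By Helly's theorem $w_N\to w$ in $L^1$
along a subsequence. By continuity
\[
\Pl\Big(\int_0^1w(s)\,ds,\int_0^1\Psi\big(\sqrt{w(s)},\cdot\big)\,ds\Big)=0 .
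\]
Let $m_i'$ have the sign of $m_i$ (either sign if $m_i=0$), and let its square
be the average of $w$ over $(\frac{i-1}N,\frac iN]$. Then $\|m-m'\|\to0$ and
$\|m'\|^2=\int w$. Jensen's inequality gives $\Pl_{\Is}(m')=0$.

b) We have $\Psi(0,t)=2\EE[\log\cosh(t+\sqrt t\,G)]-t$. Its derivative is
$\EE[2Y_t-Y_t^2]=\EE[Y_t]\le t$. As $\Psi(\pm1,t)=0$, convexity gives
$\Psi(x,t)\le t^2/2$ for all $x$. If $\xi''(1)\le1$ then $\xi_q'(s)\le s$, and
so $\theta_q(r)=\int_0^rs\,\xi_q''(s)\,ds\ge\xi_q'(r)^2/2$.
\end{proof}

\section{Spherical entropy and proof of spherical TAP formula}\label{sec:sph}

In this section $E$ is uniform on $S_{N-1}$. Write $v=1-q$ and
\[
\psi_q^{\sph}(t)=tv-\log(1+tv)=\sup_{0\le x<1}\{tvx+x+\log(1-x)\}.
\]
By convexity $\sup_{0\le r\le v}\{\xi_q'(r)vx-\theta_q(r)\}=\xi_q(vx)$.
Exchanging the two suprema shows that
\begin{equation}\label{eq:dual}
\Pl_{\sph}(m)=\Pl(q,\psi_q^{\sph}).
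\end{equation}

\begin{lem}\label{lem:band}
Assume \eqref{eq:range}. If $m\in B_N^\circ$ and $\Pl_{\sph}(m)\le\delta$, then
$I^*_{E,2\delta}(m)\ge I_{\sph}(m)-C\log N$.
\end{lem}

\begin{proof}
Write $m=\sqrt q\,u$ with $\|u\|=1$, and $\sigma=xu+\omega$ with
$\omega\perp u$. Let $x_0=(\sqrt q-N^{-1})_+$,
$A=\{x_0\le x\le x_0+N^{-1}\}$ and $\nu=E_A$. Under $E$ the variable $x$ has
density $c_N(1-x^2)^{(N-3)/2}$ with $c_N\ge1/2$. On $A$ we have
$1-x^2\ge v(1-N^{-2})$. Hence
\[
-D(\nu\|E)=\log E[A]\ge I_{\sph}(m)-C\log N .
\]
On $A$ we also have $|x-\sqrt q|\le N^{-1}$. Given $x$, the vector $\omega$ is
uniform on the sphere $|\omega|^2=Nw$ in $u^\perp$, where $w=1-x^2$. So $\nu$
satisfies (S1) and (S2) with $2\delta$.

It remains to check (S3). Let $t\le\xi'(1)$, and let $X$ be a centered Gaussian
vector in $u^\perp$ with covariance $w\,\mathrm{Id}$. The event
$N\le|X|^2/w\le N+\sqrt N$ has probability at least $c$, and the average of
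$e^{\sqrt t\,y\cdot\omega}$ over a centered sphere increases with its radius.
Therefore, for every $y\in\RR^N$,
\begin{align*}
\nu\big[e^{\sqrt t\,y\cdot\omega-t|\omega|^2/2}\,\big|\,x\big]
&\le e^{C\sqrt N}\,\EE\big[e^{\sqrt t\,y\cdot X-t|X|^2/2}\big]\\
&\le e^{C\sqrt N}(1+tw)^{-N/2}\exp\Big(\frac{tw|y|^2}{2(1+tw)}\Big).
\end{align*}
Since $|w-v|\le2/N$ and $|\hs-\omega|\le N^{-1/2}$, it follows that
\[
\log Q_\nu^{\sqrt t\hs}(y)\le-\frac N2\log(1+tv)+\frac{tv|y|^2}{2(1+tv)}
+C\sqrt N+\frac{C|y|^2}N .
\]
For $\sigma\in A$ and $y=\sqrt t\,\hs+z$ we have $\EE[|y|^2]\le N(1+tv)+C$, so
the right-hand side has mean at most $\frac N2\psi_q^{\sph}(t)+C\sqrt N$. Lemma
\ref{lem:F} b) gives $\psi_{m,\nu}(t)\le\psi_q^{\sph}(t)+CN^{-1/2}$. By
\eqref{eq:dual} we get $\Pl(m,\nu)\le2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sph}]
The lower bound on $\log Z_N$ follows from Lemma \ref{lem:band} and Theorem
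\ref{thm:gen} with $2\delta$.

For the upper bound take $\nu$ from Lemma \ref{lem:mean}. Since $\nu\ll E$ we
have $\bar q<1$. The capacity bound for the Gaussian channel
\cite[Chapter 9]{CT06} reads
$\MI(\sigma;\sqrt t\,\sigma+z)\le\frac N2\log(1+t(1-\bar q))$. Thus
$\psi_{\bar q}^{\sph}\le\bar\psi_\nu$, and $\Pl_{\sph}(\bar m)\le\delta$ by
\eqref{eq:dual}. The Poisson kernel $(1-\bar q)\|\sigma-\bar m\|^{-N}$ has mean
one under $E$, and $\nu[\|\sigma-\bar m\|^2]=1-\bar q$. By \eqref{eq:gibbs} and
Jensen's inequality,
\[
D(\nu\|E)\ge\log(1-\bar q)-\frac N2\nu\big[\log\|\sigma-\bar m\|^2\big]
\ge-\frac{N-2}2\log(1-\bar q).
\]
As $D(\nu\|E)\le CN$, this gives $I_{\sph}(\bar m)\ge-D(\nu\|E)-C$. Hence
$\Phi(\nu)\le H_{\TAP}^{\sph}(\bar m)+C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} for spherical spins]
a) Use Theorem \ref{thm:sph} with the same $\delta_N\to0$ as for Ising spins,
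and work on $\cL_N$. A point $m$ that attains the supremum to within $1$ has
$I_{\sph}(m)\ge-CN$, so $q\le1-c$. By \eqref{eq:dual}, $\Pl_{\sph}$ is a fixed
continuous function of $q\in[0,1]$, which vanishes at $q=1$. By compactness $q$
is within $o(1)$ of a zero $q'$ of this function. Moving $m$ radially to the
sphere $\|m'\|^2=q'$ changes $H_{\TAP}^{\sph}$ by $o(N)$.

b) If $\xi''(1)\le1$ then $\xi_q((1-q)x)\le x^2/2\le-x-\log(1-x)$.
\end{proof}

\appendix
\section{Standard inequalities}

For probability measures $\mu,\pi$ and a $\mu$-integrable function $X$, the
Gibbs variational inequality states that
\begin{equation}\label{eq:gibbs}
\mu[X]\le D(\mu\|\pi)+\log\pi[e^X].
\end{equation}
The relative entropy $D(\nu\|E)$ equals
$\nu(A)D(\nu_A\|E)+\nu(A^c)D(\nu_{A^c}\|E)$ minus the binary entropy of
$\nu(A)$. Hence
\begin{equation}\label{eq:cond}
D(\nu\|E)+\log2\ge\nu(A)D(\nu_A\|E)\ge-\nu(A)\log E[A].
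\end{equation}
Let $\cM$ be a convex set of probability measures that is closed in total
variation, on which $D(\cdot\|\pi)$ is not identically infinite. By
\cite[Theorems 2.1 and 2.2]{Csi75}, $D(\cdot\|\pi)$ has a unique minimizer
$\mu_*$ in $\cM$, and
\begin{equation}\label{eq:csi}
D(\mu\|\pi)\ge D(\mu\|\mu_*)+D(\mu_*\|\pi)\quad\text{for all }\mu\in\cM .
\end{equation}

Let $\gamma$ be the law of the standard Gaussian vector $G$. If $\ell$ is
$M$-Lipschitz, then \cite[Chapter 5]{BGL14}
\begin{equation}\label{eq:conc}
\EE\big[e^{\lambda(\ell(G)-\EE[\ell(G)])}\big]\le e^{\lambda^2M^2/2}
\quad\text{for all }\lambda\in\RR .
\end{equation}
For a Borel set $\mathcal B$ and $r>0$ we have \cite{Mau91}
\begin{equation}\label{eq:iso}
\PP(G\in\mathcal B)\,\PP(\mathrm{dist}(G,\mathcal B)\ge r)\le e^{-r^2/4}.
\end{equation}
The Gaussian logarithmic Sobolev inequality is equivalent to the decay of
entropy along the Ornstein-Uhlenbeck semigroup \cite[Chapter 5]{BGL14}. That
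is, for $X$ independent of $G$ and $\rho\in(0,1)$,
\begin{equation}\label{eq:OU}
D\big(\mathrm{Law}(\rho X+\sqrt{1-\rho^2}\,G)\,\big\|\,\gamma\big)
\le\rho^2D(\mathrm{Law}(X)\|\gamma).
\end{equation}

We close with the regularity of the Hamiltonian; compare
\cite[Appendix A]{Bel22}.

\begin{lem}\label{lem:lip}
There is a universal $C$ such that, with probability at least $1-e^{-N}$, the
supremum of $|H_N|$ on $B_N$ and its Lipschitz constant for $\|\cdot\|$ are at
most $CN\sqrt{\xi(1)+\xi'''(1)}$.
\end{lem}

\begin{proof}
Let $\xi$ be a polynomial and put
$A=\sum_pa_p(1+p)^3\le C(\xi(1)+\xi'''(1))$. On $B_N\times B_N$ the tensor
$N^{-p/2}\sum_{i=1}^pm^{\otimes(i-1)}\otimes v\otimes m^{\otimes(p-i)}$ has
norm at most $p$, and it is $p^2$-Lipschitz for the distance
$d=\|m-m'\|+\|v-v'\|$. So the process $v\cdot\nabla H_N(m)$ has variance at
most $NA$, and its increments have variance at most $2NAd$. The index set is
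covered by $(C/\varepsilon)^{2N}$ balls of $d$-radius $\varepsilon$. Dudley's
bound then shows that the expected supremum is at most $CN\sqrt A$. The claim
follows from \eqref{eq:conc} and the fact that $H_N(0)$ has variance $Na_0$.

For general $\xi$, this estimate shows that the truncations of $H_N$ form a
Cauchy sequence in probability in the Lipschitz norm, and the bound passes to
the limit.
\end{proof}

\end{document}
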